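\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cut}[1]{\|#1\|_{\square}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The mixing threshold for triangle-free graphs]
{The mixing threshold for triangle-free graphs via the Bochner--Bakry--Emery approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
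We locate the threshold for rapid mixing of the Glauber dynamics of $G(n,c/\sqrt n)$ conditioned to be triangle-free. It is an explicit constant $c_d=3.350\ldots$. For $c<c_d$ the relaxation time is $(1+o(1))n^2/2$ and the mixing time is polynomial, while for $c>c_d$ both are $\exp(\Theta(n^{3/2}))$. The spectral gap estimate comes from a Bochner identity whose second order term is used to average the curvature.
\end{abstract}

\maketitle

\section{Introduction}

The $\Gamma_2$-method of Bakry and Emery \cite{BE} turns a lower bound on curvature into a rate of convergence to equilibrium. A version for jump processes was developed in \cite{BCDP} for the spectral gap. Dai Pra and Posta \cite{DP} used it to bound the decay of entropy for interacting systems, including birth and death processes on an arbitrary decreasing set of configurations. Their argument splits the second derivative along the semigroup in two. Pairs of compatible moves give a nonnegative term, by a Bochner identity, and only pairs of conflicting moves remain to be estimated. For the spectral gap it is enough to control the least eigenvalue of the matrix of conflicts \cite{KKO,CCCYZ,GJ}. These criteria ask for a bound valid in every configuration.

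We are concerned with a model where no such bound is available: the random graph $G(n,p)$ conditioned to be triangle-free, in the critical window $p=c/\sqrt n$. Its free energy was computed for small $c$ by Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS2}. Variational formulas for all $c$ were obtained recently in \cite{KP,JPPS3}, and Kwan and Pham \cite{KP} showed that there is a single phase transition, at $c^*\approx4.341$. Less is known about the dynamics. The best results we are aware of are in \cite{JPPS1}: the Glauber dynamics mixes in $O(n^2\log n)$ steps if $c<1/\sqrt2$, and needs $\Omega(e^{\sqrt n})$ steps if $c$ exceeds a large unspecified constant. The range in between was left open.

Here we show that there is a sharp threshold, equal to
\begin{equation}\label{cd}
c_d:=\min_{0<\rho<1}\ \frac{\sqrt{2\log(1/\rho)}}{1-\rho}\,
\exp\left(\frac{2\rho\log(1/\rho)}{(1-\rho)^2}\right)=3.350\ldots
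\end{equation}
(Theorem \ref{main}). Below $c_d$ the spectral gap is asymptotically the same as for independent edges. Above $c_d$ the mixing time is $\exp(\Theta(n^{3/2}))$. In particular the slowdown comes strictly before the phase transition, as it does in the mean-field Potts model \cite{CDL}.

We start from the decomposition of \cite{DP}, in its quadratic form, but we keep the nonnegative term. The curvature of our model can be of order $-\sqrt n$. The retained term allows us to replace it by its mean under measures which are almost reversible. Such measures obey a mean-field equation, and a bivariate inequality shows that for $c<c_d$ this equation has only the constant solution. The idea of compensating negative curvature by a kinetic term comes from Riemannian geometry \cite{ER}. Measures with small Dirichlet form are a classical tool for hydrodynamic limits \cite{GPV}; see also \cite{LMRRW}.

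Section 2 contains the criterion, for a general hardcore model. Section 3 applies it to triangle-free graphs and proves slow mixing above $c_d$. A counting estimate needed for the latter is established in the Appendix.

\section{Generalities}

\subsection{The Bochner identity for hardcore dynamics}

Let $T$ be a finite set, $S$ a family of subsets of $T$ closed under taking subsets, and $\lambda>0$. Set $\pi(\eta):=\lambda^{|\eta|}/Z$ for $\eta\in S$, where $Z$ is the normalization. We write $\pi[f]$ for the mean of $f$, and $\eta\pm e$ for the addition and removal of an element. We call $e$ \emph{open} in $\eta$, and write $\omega_e(\eta)=1$, if $e\notin\eta$ and $\eta+e\in S$; otherwise $\omega_e(\eta)=0$. Put $\nabla_ef(\eta):=f(\eta+e)-f(\eta)$ if $e$ is open, and $\nabla_ef(\eta):=0$ if not. The generator
\[
\cL f(\eta):=\sum_{e\in\eta}[f(\eta-e)-f(\eta)]+\lambda\sum_{e\in T}\nabla_ef(\eta)
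\]
is self-adjoint in $L^2(\pi)$, with Dirichlet form $\cE(f,g)=\lambda\sum_e\pi[\nabla_ef\,\nabla_eg]$. By diagonalization, its spectral gap $\gamma$ is the best constant in
\begin{equation}\label{gap}
\gamma\,\cE(f,f)\le\pi[(\cL f)^2].
\end{equation}

Two distinct open elements $e,e'$ are \emph{compatible} if $\eta+e+e'\in S$, and we denote the indicator of this event by $\omega_{e,e'}(\eta)$. Otherwise they are in \emph{conflict}, and we write $e\sim e'$. This relation depends on $\eta$, and sums over it run over ordered pairs. Define
\[
\cE_e(g):=\lambda\sum_{e'}\pi\big[\omega_{e,e'}(\nabla_{e'}g)^2\big].
\]

\begin{proposition}\label{bochner}
For every $f:S\to\mathbb R$,
\begin{equation}\label{boch}
\pi[(\cL f)^2]=(1+\lambda)\cE(f,f)+\lambda^2\pi\Big[\sum_{e\sim e'}\nabla_ef\,\nabla_{e'}f\Big]+\lambda\sum_e\cE_e(\nabla_ef).
\end{equation}
\end{proposition}

The last term is the contribution of the admissible measure of \cite[Section 3.3]{DP}. We recall the short derivation given in \cite{GJ}.

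\begin{proof}
The family $S_e:=\{\omega_e=1\}$ is closed under taking subsets. Let $\cL_e$ be its generator. On $S_e$ we have
\[
\nabla_e\cL f=\cL_e\nabla_ef-(1+\lambda)\nabla_ef-\lambda\sum_{e':\,e'\sim e}\nabla_{e'}f .
\]
Insert this in $\pi[(\cL f)^2]=-\cE(f,\cL f)$ and use $-\pi[\ind_{S_e}\,g\,\cL_eg]=\cE_e(g)$.
\end{proof}

\subsection{Curvature in the mean}

For a probability $\nu$ on $S$ let
\begin{equation}\label{I}
I(\nu):=\cE\big(\sqrt{\nu/\pi},\sqrt{\nu/\pi}\big)
=\sum_{\eta,e}\omega_e(\eta)\Big(\sqrt{\nu(\eta+e)}-\sqrt{\lambda\nu(\eta)}\Big)^2 .
\end{equation}
Let $k(\eta):=\max_e|\{e':e'\sim e\}|$.

\begin{proposition}\label{crit}
Suppose that $V:S\to[0,\infty)$ satisfies $\lambda\sum_{e\sim e'}\xi_e\xi_{e'}\ge-V(\eta)\sum_e\xi_e^2$ for all $\eta\in S$ and $\xi\in\mathbb R^T$. Then $\gamma\ge1-v$, where
\[
v:=\sup\big\{\nu[V]:\ I(\nu)\le\nu[V+\lambda(1+k)]\big\}.
\]
\end{proposition}

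\begin{proof}
Write $g_e:=\nabla_ef$. By \eqref{boch},
\[
\pi[(\cL f)^2]\ge\cE(f,f)+\lambda\sum_e\big(\cE_e(g_e)-\pi[Vg_e^2]\big).
\]
Suppose that the summand of index $e$ is negative, and let $\nu:=g_e^2\pi/\pi[g_e^2]$. The function $g_e$ vanishes off $S_e$, and one leaves $S_e$ only by adding $e$ or an element in conflict with it. Hence
\[
\pi[g_e^2]\,I(\nu)\le\cE(g_e,g_e)\le\cE_e(g_e)+\lambda\pi[(1+k)g_e^2]\le\pi[g_e^2]\,\nu[V+\lambda(1+k)].
\]
So $\nu[V]\le v$, and the summand is at least $-v\,\pi[g_e^2]$. Since $v\ge0$, this bound holds for every $e$. Now use \eqref{gap}.
\end{proof}

A bound on $I(\nu)$ gives an approximate form of detailed balance.

\begin{lemma}\label{rev}
For every probability $\nu$ and every function $\Psi$ on $S\times T$,
\[
\Big|\nu\Big[\sum_{e\in\eta}\Psi(\eta-e,e)\Big]-\lambda\,\nu\Big[\sum_e\omega_e(\eta)\Psi(\eta,e)\Big]\Big|
\le\|\Psi\|_\infty\Big(I(\nu)+2\sqrt{\lambda|T|I(\nu)}\Big).
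\]
\end{lemma}

\begin{proof}
The left side is at most $\|\Psi\|_\infty\sum_{\eta,e}\omega_e|\nu(\eta+e)-\lambda\nu(\eta)|$. Apply $|s^2-t^2|\le(s-t)^2+2t|s-t|$ with $t=\sqrt{\lambda\nu(\eta)}$, and then the Cauchy--Schwarz inequality.
\end{proof}

\section{Triangle-free graphs}

\subsection{The Glauber dynamics}

Let $T$ be the set of pairs of $\{1,\dots,n\}$ and $S$ the set of triangle-free graphs. Fix $c>0$, and put $p:=c/\sqrt n$ and $\lambda:=p/(1-p)$. Then $\pi$ is the law of $G(n,p)$ conditioned to be triangle-free.

A step of the Glauber dynamics selects a uniform pair and tosses a coin with success probability $p$. The pair is made present if the toss succeeds and no triangle results, and is made absent otherwise. The transition matrix is $\mathrm{Id}+\cL/((1+\lambda)|T|)$. It is an average of orthogonal projections, so its relaxation time is $t_{\rm rel}=(1+\lambda)|T|/\gamma$. Let $t_{\rm mix}$ be the number of steps needed to come within total variation distance $1/4$ of $\pi$ from the worst initial graph.

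\begin{theorem}\label{main}
Let $c_d$ be given by \eqref{cd}, fix $c>0$, and let $n\to\infty$.
\begin{enumerate}
\item If $c<c_d$, then $\gamma\to1$. Thus $t_{\rm rel}=(1+o(1))n^2/2$. Moreover $t_{\rm mix}=O(n^{7/2}\log n)$.
\item If $c>c_d$, then $t_{\rm rel}$ and $t_{\rm mix}$ are both $\exp(\Theta(n^{3/2}))$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $c<1/\sqrt2$ the bound $O(n^2\log n)$ of \cite{JPPS1} on the mixing time is better than ours. We do not determine the exact order of $t_{\rm mix}$ for $1/\sqrt2\le c<c_d$, and we do not treat $c=c_d$.
\end{remark}

\subsection{The mean-field equation}

A \emph{kernel} is a bounded symmetric measurable function on $[0,1]^2$, also viewed as an integral operator. Let $\cW_B$ be the set of kernels with values in $[0,B]$. Matrices of size $n$ are identified with step functions on $[0,1]^2$. Products and exponentials of kernels are pointwise, $\ip{\cdot}{\cdot}$ is the $L^2$ product, and
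\[
(U\circ W)(x,y):=\int U(x,z)W(z,y)\,dz,\qquad t(W):=\ip{W}{W\circ W}.
\]
The cut norm is $\cut{E}:=\sup_{|f|,|g|\le1}|\ip{f}{Eg}|$. For any bounded $X$ on $[0,1]^2$,
\begin{equation}\label{cutb}
\|X\circ E\|_1\le\|X\|_\infty\cut E .
\end{equation}
The distance $\delta_\square(U,W)$ is the infimum of $\cut{U-W}$ over measure preserving relabelings of $U$. We use two standard facts \cite{Lo}: $\cW_B$ is compact for $\delta_\square$, and homomorphism densities are continuous on it.

The mean-field equation of the model is
\begin{equation}\label{mf}
W=c\,e^{-W\circ W}.
\end{equation}
It has exactly one constant solution $w$, given by $w=ce^{-w^2}$. Let $W_{a,b}$ be equal to $a$ when $x,y$ lie in the same half of $[0,1]$, and to $b$ otherwise. Kernels of this form were used for lower tails by Zhao \cite{Zh}. The kernel $W_{a,b}$ solves \eqref{mf} if and only if
\begin{equation}\label{ab}
b=ce^{-ab},\qquad a=ce^{-(a^2+b^2)/2}.
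\end{equation}
For $\rho=a/b<1$ this is equivalent to $b^2=\beta(\rho)$ and $c=\Phi(\rho)$, where
\[
\beta(\rho):=\frac{2\log(1/\rho)}{(1-\rho)^2},\qquad\Phi(\rho):=\sqrt{\beta(\rho)}\,e^{\rho\beta(\rho)} .
\]
Note that $c_d=\min\Phi$.

\begin{lemma}\label{num}
We have $\beta\ge4.9$ on $(0,1)$, and $c_d<3.351$. For every $c>c_d$, \eqref{ab} has a solution with
\begin{equation}\label{stab}
0<a<b/50,\qquad b^2>8,\qquad ab^3<(1+ab)(1+a^2)<1.2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\log(1/\rho)-2.45(1-\rho)^2$ vanishes at $1$. Its only local minimum in $(0,1)$ is at $2/7$, where it equals $\log3.5-1.25>0$. So $\beta\ge4.9$. It follows that $\Phi>3.351$ on $[0.085,1)$, whereas $\Phi(0.015)<3.351$.

Now let $\rho\le0.085$ and $L:=\log(1/\rho)$. The quantity $\vartheta:=-\rho\beta'/\beta=1/L-2\rho/(1-\rho)$ lies in $[0,1/3]$. Indeed $\rho L\le0.21$, and if $L<3$ then $\vartheta\le0.41-2e^{-3}$. Differentiation gives
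\[
2L\rho\,(\log\Phi)'=G(\rho):=\rho\beta^2-(1+\rho\beta)(1+\rho^2\beta),
\]
\[
G'\ge\beta\big[\beta(1/3-3\rho^2)-1-2\rho\big]>0 .
\]
Since $G(0+)=-1$ and $G(0.02)>0$, the function $G$ has a single zero $\rho_d<0.02$ in this range, and $\Phi$ decreases from $+\infty$ to $c_d$ on $(0,\rho_d]$. Take $\rho<\rho_d$ with $\Phi(\rho)=c$. Then $G(\rho)<0$, $b^2\ge\beta(0.02)>8$ and $ab\le0.02\,\beta(0.02)<0.17$. This gives \eqref{stab}.
\end{proof}

To exclude all nonconstant solutions below $c_d$ we need the following inequality.

\begin{lemma}\label{key}
Let $0<\rho\le0.085$ and $L=\log(1/\rho)$. For all $0<g\le f\le1$,
\[
f\log\frac1g-g\log\frac1f\ \ge\ (L+1)f-\frac{fg}\rho-0.45(1-f)+\frac{0.21}\rho(g-\rho f)^2 .
\]
\end{lemma}

\begin{proof}
The left side minus the right side is concave in $f$, so it is enough to check the two endpoints.

\emph{Case $f=1$.} With $s=g/\rho\le1/\rho$ we have
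\[
s-1-\log s=\int_1^s\frac{r-1}r\,dr\ge\frac\rho2(s-1)^2=\frac{(g-\rho)^2}{2\rho},
\]
which is more than is needed.

\emph{Case $f=g$.} It suffices that $0.79g^2/\rho-(L+1.45)g+0.45\ge0$. This holds if $\rho(L+1.45)^2\le1.422$. The left side of the last inequality increases on $(0,0.085]$ and is below $1.31$ at $0.085$.
\end{proof}

\begin{proposition}\label{uniq}
If $c<c_d$, the only kernel solving \eqref{mf} is the constant $w$.
\end{proposition}

\begin{proof}
Let $W$ be a nonconstant solution. Then $ce^{-c^2}\le W\le c$. In this proof $b$ denotes the essential supremum of $W$.

\emph{Step 1: $b^2\ge4.9$.} Let $m:=\int W$, $E:=W-m$ and $\sigma:=\|E\|_2>0$. By \eqref{mf},
\[
\ip{E}{\log W}=-\ip{E}{W\circ W}=-2m\|E\ind\|_2^2-t(E)\le\sigma^3 .
\]
Let $X,X'$ be the values of $W$ at two independent uniform points. Since $\beta\ge4.9$,
\[
\ip{E}{\log W}=\tfrac12\,\mathbb E\Big[(X-X')\log\frac X{X'}\Big]\ge\frac{4.9}{4b^2}\,\mathbb E|X-X'|^3 .
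\]
It remains to see that $\mathbb E|X-X'|^3\ge4\sigma^3$. Let $\mu$ be the law of $X-m$ minus the uniform law on $\{\pm\sigma\}$. It annihilates affine functions, and $|x|^3$ is a positive multiple of $\int_0^\infty(\cos sx-1+s^2x^2/2)s^{-4}ds$. Hence $\iint|x-y|^3\mu(dx)\mu(dy)\ge0$, that is,
\[
\mathbb E|X-X'|^3+4\sigma^3\ge\mathbb E\big[|\sigma+(X-m)|^3+|\sigma-(X-m)|^3\big].
\]
Dropping the absolute values shows that the right side is at least $8\sigma^3$.

\emph{Step 2: two extremal rows.} Set
\[
\ell:=\log(c/b),\qquad\rho:=\ell/b^2,\qquad\kappa:=b^2/2,\qquad L:=\log(1/\rho).
\]
Here $\ell>0$, as it is the essential infimum of $W\circ W$. We know that $c<3.351$ and $b^2\ge4.9$, and $b^2\log(3.351/b)$ is decreasing in this range of $b$. Therefore
\begin{equation}\label{range}
\kappa\ge2.45,\qquad\ell=2\kappa\rho\le0.415,\qquad\rho\le0.085,\qquad\kappa\sqrt\rho\le0.714 .
\end{equation}
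Moreover $be^{\rho b^2}=c<\Phi(\rho)$, so $b^2<\beta(\rho)$. In other words,
\begin{equation}\label{sub}
\kappa(1-\rho)^2<L .
\end{equation}

Almost every row $W_x:=W(x,\cdot)$ satisfies $W_x=ce^{-WW_x}\le b$. By this equation, a weakly convergent sequence of such rows converges almost everywhere. Take pairs of rows whose scalar products tend to $\ell$, pass to the limit along a subsequence, and divide by $b$. We obtain $u,v:[0,1]\to(0,1]$ with
\begin{equation}\label{uv}
\int uv=\rho,\qquad\log\frac1u+\ell=b\,Wu,\qquad\log\frac1v+\ell=b\,Wv .
\end{equation}
Let $f:=\max(u,v)$, $g:=\min(u,v)$ and $J:=\{u\ge v\}$. Write $\bar f:=\int f$ and $\tilde f:=\int_Jf-\int_{J^c}f$, and similarly for $g$. Note that $\int fg=\rho$ and $\bar g\le\sqrt\rho$. We derive incompatible bounds on $y:=\kappa\bar f$.

\emph{Step 3: $y>1.48$.} By Jensen's inequality, \eqref{uv} and $W\le b$,
\begin{align*}
\bar f\log\frac{\bar f}\rho+\ell\bar f&\le\int f\Big(\log\frac1g+\ell\Big)\le b^2\Big(\int_Ju\int v+\int_{J^c}v\int u\Big)\\
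&=\kappa\big[\bar f(\bar f+\bar g)+\tilde f(\tilde g-\tilde f)\big]\le\kappa\bar f\big(\bar f+\tfrac54\bar g\big).
\end{align*}
In the last step we used $\tilde f(\tilde g-\tilde f)\le\tilde g^2/4\le\bar f\bar g/4$. Dividing by $\bar f$ and using \eqref{range},
\[
y-\log y\ge\log(2/\ell)+\ell-0.893\ge1.09 .
\]
The convex function $y-\log y$ is below $1.09$ at $0.65$ and at $1.48$, so $y\notin[0.65,1.48]$. On the other hand \eqref{uv} gives $u\ge e^{-2y}$. Thus $ye^{2y}\ge\kappa\ge2.45$, which forces $y>0.65$.

\emph{Step 4: $y<1.47$.} By \eqref{uv},
\[
\int_J\Big[u\Big(\log\frac1v+\ell\Big)-v\Big(\log\frac1u+\ell\Big)\Big]
=b\int_J\!\int W(x,x')\,[u(x)v(x')-v(x)u(x')]\,dx'dx .
\]
The integral over $J\times J$ vanishes by antisymmetry. On $J\times J^c$ the last bracket is $f(x)f(x')-g(x)g(x')\ge0$, so we may bound $W$ by $b$. We add the analogous estimate for $J^c$, with $u$ and $v$ exchanged, and use $\ell=2\kappa\rho$. This yields
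\begin{equation}\label{det}
\int\Big(f\log\frac1g-g\log\frac1f\Big)\le\kappa\big[(\bar f-\rho)^2-(\bar g-\rho)^2+\tilde g^2-\tilde f^2\big].
\end{equation}
Since $(1-\rho^2)(\tilde g^2-\tilde f^2)=(\tilde g-\rho\tilde f)^2-(\tilde f-\rho\tilde g)^2$, \eqref{range} gives
\[
\kappa(\tilde g^2-\tilde f^2)\le\frac{0.21}\rho\int(g-\rho f)^2 .
\]
Integrating Lemma \ref{key} and comparing with \eqref{det}, we get
\[
L\bar f-1.45(1-\bar f)\le\kappa(\bar f-\rho)^2 .
\]
Now $\bar f(1-\rho)^2-(\bar f-\rho)^2=(1-\bar f)(\bar f-\rho^2)$, so \eqref{sub} implies
\[
\kappa(1-\bar f)(\bar f-\rho^2)<1.45(1-\bar f).
\]
Hence $\bar f<1$ and $y<1.45+\kappa\rho^2<1.47$, contradicting Step 3.
\end{proof}

\subsection{Below the threshold}

Let $A$ be the adjacency matrix of $\eta$, with extreme eigenvalues $\theta_-\le0\le\theta_+$. Let $d_x$ be the degree of $x$ and $\Delta$ the maximum degree. Let $\omega=(\omega_{xy})$ be the matrix of open pairs, with zero diagonal. In this subsection, powers and traces of matrices are the usual unnormalized ones.

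\begin{proof}[Proof of Theorem \ref{main}(1)]
Two open pairs are in conflict exactly when they have the form $xy,xz$ with $yz\in\eta$. For $\xi$ supported on open pairs we thus have
\[
\sum_{e\sim e'}\xi_e\xi_{e'}=\sum_x\sum_{y,z}\xi_{xy}A_{yz}\xi_{xz}\ge2\theta_-\sum_e\xi_e^2 .
\]
So Proposition \ref{crit} applies with $V:=2\lambda|\theta_-|$. We have $|\theta_-|\le\Delta$ and $k\le2\Delta$. To get $\gamma\ge1-o(1)$, it is therefore enough to prove that $\nu[|\theta_-|]=o(\sqrt n)$ for every sequence $\nu=\nu_n$ such that
\begin{equation}\label{class}
I(\nu)\le\lambda+4\lambda\,\nu[\Delta].
\end{equation}

\emph{Step 1: degrees.} Let $D:=5\lambda n$ and $\chi:=\ind(\Delta\le D)$. Let $I_{x,j}$ be the part of the sum \eqref{I} where $x\in e$ and $d_x(\eta)=j-1$, so that $\sum_{x,j}I_{x,j}=2I(\nu)$. From $s^2\le2t^2+2(s-t)^2$ we get
\[
m_{x,j}:=j\,\nu(d_x=j)\le2\lambda n\,\nu(d_x=j-1)+2I_{x,j}.
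\]
Thus $m_{x,j}\le m_{x,j-1}/2+2I_{x,j}$ for $j>\lceil4\lambda n\rceil$. Iterating, and summing over $j>D$ and over $x$, gives $\nu[(1-\chi)\Delta]\le8I(\nu)+o(1)$. Together with \eqref{class} and $\lambda D=O(1)$, this shows that
\begin{equation}\label{apriori}
I(\nu)=O(1),\qquad\nu[(1-\chi)\Delta]=O(1),\qquad\nu[1-\chi]=O(n^{-1/2}).
\end{equation}
In particular the error in Lemma \ref{rev} is $O(n^{3/4})\|\Psi\|_\infty$.

\emph{Step 2: open pairs.} We use Chen's method for Poisson approximation \cite{Ch}. Define the matrices
\[
N:=A^2,\qquad q:=\lambda^2\omega^2,\qquad R_{xy}:=\omega_{xy}-e^{-q_{xy}},\qquad\zeta:=R^3/n^2 .
\]
The entries of $q$, $R$ and $\zeta$ are uniformly bounded. For integers $j\ge0$ and reals $r\ge0$ let $\varphi(j,r):=\int_0^1s^je^{-rs}ds$. This function is bounded by $1$ and is $1$-Lipschitz in $r$. Moreover
\begin{equation}\label{stein}
r\varphi(j,r)-j\varphi(j-1,r)=\ind(j=0)-e^{-r},
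\end{equation}
where the second term is read as zero for $j=0$. Put $\psi_{xy}:=\chi\,\zeta_{xy}\,\varphi(N_{xy},q_{xy})$. We evaluate in two ways
\[
\Sigma:=\nu\Big[\sum_{x\ne y}\sum_zA_{xz}A_{zy}\,\psi_{xy}(\eta-xz-zy)\Big].
\]

First apply Lemma \ref{rev} to the edge $zy$, and then to the edge $xz$. The two test functions are bounded by $2(D+1)$ and $2\lambda n$ respectively. The indicator that $xz$ and $zy$ are compatible is $\omega_{xz}\omega_{zy}(1-A_{xy})$, and $\chi\sum_{x,y}A_{xy}\le nD$. Hence
\[
\Sigma=\nu\Big[\sum_{x\ne y}q_{xy}\psi_{xy}\Big]+O(n^{3/2}).
\]

Second, only graphs with $\Delta\le D+2$ contribute to $\Sigma$. For these the sum has $O(n^2)$ nonzero terms, and deleting an edge changes $O(\sqrt n)$ entries of $\omega$. Consequently each entry of $q$ changes by $O(n^{-1/2})$, each row of $R$ by $O(\sqrt n)$ in $\ell^1$ norm, and each entry of $\zeta$ by $O(n^{-1/2})$. Deleting $xz$ and $zy$ lowers $N_{xy}$ by exactly one. Using \eqref{apriori},
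\[
\Sigma=\nu\Big[\chi\sum_{x\ne y}\zeta_{xy}N_{xy}\,\varphi(N_{xy}-1,q_{xy})\Big]+O(n^{3/2}).
\]

Subtract the two expressions and use \eqref{stein}. For $x\ne y$ we have $\omega_{xy}=\ind(N_{xy}=0)$ unless $xy\in\eta$. We conclude that
\[
n^{-2}\,\nu[\Tr R^4]=\nu\Big[\sum_{x,y}R_{xy}\zeta_{xy}\Big]=O(n^{3/2}).
\]
Consider the kernel $U:=\lambda\sqrt n\,\omega$, for which $U\circ U=q$. Since $\cut R^4\le n^{-4}\Tr R^4$, we have $\cut{U-ce^{-U\circ U}}\to0$ in $\nu$-probability. By \eqref{cutb}, the map $W\mapsto\cut{W-ce^{-W\circ W}}$ is continuous on the compact space $\cW_{2c}$. By Proposition \ref{uniq}, it vanishes only at $w$. Therefore
\begin{equation}\label{Uw}
\cut{U-w}\to0\quad\text{in $\nu$-probability.}
\end{equation}

\emph{Step 3: eigenvalues.} For $0\le j\le6$ let
\[
s_j:=\nu\Big[\chi\sum_{x_1,\dots,x_6\text{ distinct}}\ \prod_{i=1}^j\lambda\omega_{x_ix_{i+1}}\prod_{i=j+1}^6A_{x_ix_{i+1}}\Big],\qquad x_7:=x_1 .
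\]
For $j<6$ apply Lemma \ref{rev} to the edge $x_{j+1}x_{j+2}$. The test function is $\chi$ times the sum of the products of the other five factors, and is at most $2D^4$. Since $\chi$ and $\omega$ can only increase when an edge is deleted, we get $s_j\le s_{j+1}+O(n^{11/4})$. By \eqref{Uw} and the continuity of the density of $6$-cycles,
\[
s_0\le\lambda^6\nu[\Tr\omega^6]+o(n^3)=(w^6+o(1))n^3 .
\]
In a triangle-free graph, a closed walk of length $6$ with a repeated vertex has $x_i=x_{i+2}$ for some $i$ modulo $6$. The number of such walks is at most
\[
6\Delta\Tr A^4\le6\Delta\big(n^{3/4}\Tr A^2+n^{-3/4}\Tr A^6\big).
\]
It follows that $\nu[\chi\Tr A^6]\le(w^6+o(1))n^3$.

Lemma \ref{rev} with $\Psi=1$, together with \eqref{apriori} and \eqref{Uw}, gives $\nu[\chi|\eta|]=(w/2+o(1))n^{3/2}$. As $\theta_+\ge2|\eta|/n$, Jensen's inequality yields $\nu[\chi\theta_+^6]\ge(w^6-o(1))n^3$. Thus
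\[
\nu[\chi\theta_-^6]\le\nu[\chi(\Tr A^6-\theta_+^6)]=o(n^3).
\]
With \eqref{apriori} this gives $\nu[|\theta_-|]=o(\sqrt n)$, and so $\gamma\ge1-o(1)$. The test function $\ind(e\in\eta)$ in the Poincar\'e inequality gives $\gamma\le1+\lambda$.

\emph{Step 4: mixing time.} After $\lceil3|T|\log n\rceil$ steps, each pair is present with probability at most $p+n^{-3}$. With probability at least $0.9$ the chain is then at a graph $\eta$ with $|\eta|\le10pn^2$, for which $\log(1/\pi(\eta))=O(n^{3/2}\log n)$. After $t$ further steps from $\eta$, the distance from $\pi$ is at most $\pi(\eta)^{-1/2}e^{-t/t_{\rm rel}}$ \cite[Chapter 12]{LPW}. The bound on $t_{\rm mix}$ follows.
\end{proof}

\subsection{Above the threshold}

Let $B:=3c$ and $h(x):=x\log(x/c)-x$. Define on $\cW_B$
\[
F(W):=\frac12\int h(W)+\frac16\,t(W).
\]
This functional is lower semicontinuous for $\delta_\square$, because $h$ is convex and cut convergence implies weak convergence. Let $H(x|y):=x\log(x/y)-x+y$, which is at least $(x-y)^2/(2B)$ for $x,y\le B$. If $U$ is bounded away from zero and $E=W-U$, then
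\begin{multline}\label{expand}
F(W)-F(U)=\frac12\int H(W|U)+\frac12\ip{E}{\log(U/c)+U\circ U}\\
+\frac12\ip{U}{E\circ E}+\frac16\,t(E).
\end{multline}
From now on $c>c_d$, the numbers $a,b$ are those of Lemma \ref{num}, and $W_*$ denotes either $w$ or $W_{a,b}$.

\begin{proposition}\label{locmin}
We have $F(W)>F(W_*)$ for all $W\in\cW_B$ such that $\delta_\square(W,W_*)$ is positive and small enough.
\end{proposition}

\begin{proof}
Let $W$ run through a sequence with $\cut{W-W_*}\to0$ and $F(W)\le F(W_*)$. We must show that eventually $\delta_\square(W,W_*)=0$. Take $U=W_*$ in \eqref{expand}. The linear term is zero and the last two terms tend to zero, so $\|W-W_*\|_2\to0$. If $W_*=w$, then $\ip{w}{E\circ E}\ge0$ and \eqref{expand} is at least $\|E\|_2^2/(4B)-\|E\|_2^3/6$. This settles the constant case. Let now $W_*=W_{a,b}$.

\emph{Step 1: kernels with two blocks.} Take blocks of measures $(1\pm\tau)/2$, with inner values $a'\pm\sigma$ and cross value $b'$. Then
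\[
8F=\sum_\pm\Big[(1\pm\tau)^2h(a'\pm\sigma)+\tfrac16(1\pm\tau)^3(a'\pm\sigma)^3\Big]+(1-\tau^2)\big[2h(b')+b'^2(a'+\tau\sigma)\big].
\]
This is invariant under $(\sigma,\tau)\mapsto(-\sigma,-\tau)$. By \eqref{ab}, the point $(a',b',\sigma,\tau)=(a,b,0,0)$ is critical. The Hessian there is block diagonal, with blocks
\[
2\begin{pmatrix}a+1/a&b\\ b&a+1/b\end{pmatrix},\qquad
\begin{pmatrix}2(a+1/a)&a^2-b^2\\ a^2-b^2&4(b-a)\end{pmatrix}.
\]
Both are positive definite by \eqref{stab}, so the point is a strict local minimum.

\emph{Step 2: a single row.} Consider on $[0,\infty)^2$ the function
\[
\Gamma(z):=\tfrac12\big(h(z_1)+h(z_2)\big)+\tfrac18\big(az_1^2+2bz_1z_2+az_2^2\big).
\]
We claim that its minimizers are exactly $(a,b)$ and $(b,a)$. The minimum is attained at an interior point, where
\[
\log(c/z_1)=(az_1+bz_2)/2,\qquad\log(c/z_2)=(bz_1+az_2)/2 .
\]
Put $z_0:=2/(b-a)$. If $z_2/z_1=e^{2s}$ with $s>0$, these equations give $z_2-z_1=2sz_0$ and
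\[
\log c=\log\frac{z_0s}{\sinh s}+\frac{b+a}{b-a}\,s\coth s .
\]
The right side is strictly increasing in $s$. Indeed $s\coth s$ increases, and the derivative of $\log(s/\sinh s)+s\coth s$ is $1/s-s/\sinh^2s>0$. So $(a,b)$ is the only critical point with $z_1<z_2$.

Letting $s\to0$ gives $\log c>\log z_0+(a+b)z_0/2$. Hence a critical point $(z,z)$ has $z>z_0$, and the second derivative there in the direction $(1,-1)$ is $1/z-1/z_0<0$. The claim follows. The two minima are nondegenerate because $ab^3<4$.

\emph{Step 3: general kernels.} Partition $[0,1]$ into $J_1,J_2$ according to which of the two rows of $W_*$ is closer to $W_x$ in $L^2$. This partition differs from the two halves on a set of measure $o(1)$. Let $\alpha_i:=|J_i|$, and let $U=(U_{ij})$ be the block average of $W$. Let $z(x),\bar z(x)\in[0,B]^2$ be the averages of $W_x$ and $U_x$ over $J_1$ and $J_2$. For $x\in J_1$ we have, uniformly, $\bar z\to(a,b)$ and $z_1\le z_2+o(1)$.

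With this $U$, the linear term in \eqref{expand} vanishes and $\|E\|_2\to0$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Applying this on each $J_i\times J_j$,
\[
\frac12\int H(W|U)\ge\int\sum_j\alpha_jH(z_j|\bar z_j)\,dx .
\]
For $\e\in(0,1)$ we therefore have
\begin{multline*}
F(W)-F(U)\ge\frac\e{4B}\|E\|_2^2-\frac16\|E\|_2^3\\
+\int\Big[(1-\e)\sum_j\alpha_jH(z_j|\bar z_j)+\frac12\sum_{i,j}\alpha_i\alpha_jU_{ij}(z_i-\bar z_i)(z_j-\bar z_j)\Big]dx .
\end{multline*}
For $x\in J_1$, view the bracket as a function of $z$. It vanishes together with its gradient at $\bar z$. Along the sequence, and as $\e\to0$, it converges to $\Gamma(z)-\Gamma(a,b)$, uniformly on $[0,B]^2$ and in $C^2$ near $(a,b)$. By Step 2, for a small fixed $\e$ it is eventually nonnegative on $\{z_1\le z_2+1\}$, a set which excludes $(b,a)$. The same argument applies to $J_2$.

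Thus eventually $F(W)\ge F(U)+\e\|E\|_2^2/(8B)$. By Step 1, this forces $E=0$ and $\delta_\square(U,W_*)=0$.
\end{proof}

It remains to relate $F$ to $\pi$. Let $W_\eta:=\sqrt n\,A$, and $Z(\cS):=\sum_{\eta\in\cS}\lambda^{|\eta|}$ for $\cS\subseteq S$. A graph is called \emph{$(B,\delta)$-uniform} if $\sum_{x\in X,y\in Y}A_{xy}\le B|X||Y|/\sqrt n$ whenever $|X|,|Y|\ge\delta n$.

\begin{proposition}\label{count}
Let $\e>0$.
\begin{enumerate}
\item $\liminf_nn^{-3/2}\log Z(\{\eta\in S:\cut{W_\eta-W_*}\le\e\})\ge-F(W_*)$.
\item There is $\delta>0$ such that, for large $n$, every nonempty set $\cS\subseteq S$ of $(B,\delta)$-uniform graphs satisfies
\[
n^{-3/2}\log Z(\cS)\le\e-\inf\{F(W):W\in\cW_B,\ \cut{W-W_\eta}\le\e\text{ for some }\eta\in\cS\}.
\]
\end{enumerate}
\end{proposition}

The asymptotics of $\log Z(S)$ are due to \cite{KP,JPPS3}. Since we need the localized form above, the Appendix gives a direct argument.

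\begin{proof}[Proof of Theorem \ref{main}(2)]
Take $r>0$ small, and in particular $4r<\delta_\square(w,W_{a,b})$. By Proposition \ref{locmin}, compactness and lower semicontinuity, there is $\e\in(0,r)$ such that
\[
F(W)\ge F(W_*)+3\e\qquad\text{for }W\in\cW_B,\ \ r\le\delta_\square(W,W_*)\le4r .
\]
Let $\delta$ be given by Proposition \ref{count}(2), and set
\begin{align*}
\cS_0&:=\{\eta\in S:\ \cut{W_\eta-W_*}\le\min(r,c\delta^2/2)\},\\
\cS_1&:=\{\eta\in S:\ \eta\text{ is $(B,\delta)$-uniform},\ 2r\le\delta_\square(W_\eta,W_*)\le3r\}.
\end{align*}
Start the chain $(\eta_t)$ from $\pi(\cdot\,|\cS_0)$. Its law at any time is at most $\pi/\pi(\cS_0)$. So for large $n$ and every $t$, the probability that $\eta_t\in\cS_1$ is at most $Z(\cS_1)/Z(\cS_0)\le e^{-\e n^{3/2}}$.

Since $W_*\le c$, the graph $\eta_0$ is $(B/2,\delta)$-uniform. Every edge of $\eta_t\setminus\eta_0$ had a successful last toss, so this graph is stochastically dominated by $G(n,p)$. By Chernoff's bound and a union bound over $X,Y$, it is $(B/2,\delta)$-uniform except with probability $e^{-\Omega(n^{3/2})}$. Outside this event $\eta_t$ is $(B,\delta)$-uniform.

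One step changes $W_\eta$ by at most $2n^{-3/2}$ in cut norm. A union bound over time now shows that, with probability $1-o(1)$, the chain stays within distance $2r$ of $W_*$ for $e^{\Omega(n^{3/2})}$ steps. The neighborhoods obtained for $w$ and for $W_{a,b}$ are disjoint. Hence $t_{\rm mix}\ge e^{\Omega(n^{3/2})}$.

Conversely, in $\lceil3|T|\log n\rceil$ steps all pairs are selected with probability at least $1/2$. Given this, all last tosses fail with probability $(1-p)^{|T|}$, and the chain then ends at the empty graph wherever it started. So $t_{\rm mix}\le e^{O(n^{3/2})}$. Finally, $t_{\rm mix}$ and $t_{\rm rel}$ agree up to a factor $O(\log(1/\min\pi))=O(n^2\log n)$ \cite[Chapter 12]{LPW}.
\end{proof}

\section{Appendix: Proof of Proposition \ref{count}}

We compare independent edges with a weighted version of the triangle-free process (see \cite{Bo}). Let $W$ be a symmetric $n\times n$ matrix with entries in $[0,B]$, and put $Q:=W\circ W$ and $B':=Be^{B^2}$. Below, $C$ denotes constants depending only on $B$.

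Consider a growing graph $(\eta_s)_{0\le s\le1}$, initially empty, in which each absent pair is added at a predictable rate at most $B'/\sqrt n$. Let $\omega_s$ be the matrix of pairs which are nonadjacent and have no common neighbor. Set
\[
E_s:=W_{\eta_s}-sW,\qquad Y_s:=\omega_s\,e^{s^2Q},
\]
and let $\tau$ be the first time some degree exceeds $2B'\sqrt n$.

\begin{lemma}\label{track}
For every $K\ge1$ there is $M=M(B,K)$ with the following property. For every matrix $\phi$ with $|\phi|\le B$ and every $\e>0$, with probability at least $1-e^{-K\e n^{3/2}}$,
\[
|\ip{\phi}{Y_s-1}|\le\e+M\Big(\cut{E_s}+\int_0^s\cut{E_r}\,dr+n^{-1/2}\Big)\qquad\text{for all }s\le1,\ s<\tau .
\]
\end{lemma}

\begin{proof}
We may take $\phi$ symmetric. Let
\[
\Lambda_s:=s^2Q+s(W\circ E_s+E_s\circ W),\qquad\tilde Y_s:=\omega_se^{\Lambda_s}.
\]
Before $\tau$ we have $|\Lambda_s|\le C$, so $\|\tilde Y_s-Y_s\|_1\le C\cut{E_s}$ by \eqref{cutb}. Also $|\ip{\phi}{\tilde Y_0-1}|\le B/n$. Between jumps $\frac d{ds}\Lambda_s=W\circ E_s+E_s\circ W$, and hence $|\frac d{ds}\ip{\phi}{\tilde Y_s}|\le C\cut{E_s}$.

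Suppose $xz$ is added at time $s$. For $y\ne x,z$, the entry $\tilde Y_{xy}=\tilde Y_{yx}$ is multiplied by
\[
(1-A_{zy})e^{sW_{zy}/\sqrt n}=1-E_{zy}/\sqrt n+O\big(1/n+A_{zy}/\sqrt n\big),
\]
and likewise with $x$ and $z$ exchanged. The only other change is at the pair $xz$ itself. The jump of $\ip{\phi}{\tilde Y}$ is therefore
\[
-2n^{-3/2}(X_{xz}+X_{zx})+O(n^{-2}),\qquad X:=(\phi\tilde Y_{s-})\circ E_{s-}.
\]
The degree bound gives $|X|\le C$, and \eqref{cutb} gives $\|X\|_1\le C\cut{E_{s-}}$. So the jump caused by $e$ has size at most $n^{-3/2}J_s(e)$, where $J$ is predictable and
\[
0\le J\le C,\qquad\sum_eJ_s(e)\le Cn^2\big(\cut{E_{s-}}+n^{-1/2}\big).
\]
Set $J=0$ after $\tau$. If $e_i$ is the edge added at time $s_i$, then
\[
\exp\Big(K\sum_{s_i\le s}J_{s_i}(e_i)-\frac{B'}{\sqrt n}\int_0^s\sum_e\big(e^{KJ_r(e)}-1\big)dr\Big)
\]
is a supermartingale starting at $1$. The probability that it ever exceeds $e^{K\e n^{3/2}}$ is at most $e^{-K\e n^{3/2}}$. Since $e^{KJ}-1\le Ke^{KC}J$, the lemma follows.
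\end{proof}

Let $\PP$ be the law of the process with rates $W_e/\sqrt n$, and $\QQ$ the law of the process with rates $W_eY_{s-}(e)/\sqrt n$. No triangle appears under $\QQ$. On triangle-free paths with $\tau>1$,
\[
\log\frac{d\PP}{d\QQ}=-\sum_is_i^2Q_{e_i}+\frac{n^{3/2}}2\int_0^1\ip{W}{Y_s-1}\,ds+O(n).
\]
The sum equals $\frac12n^{3/2}\int_0^1s^2\,d\ip{Q}{W_{\eta_s}}$. Integrating by parts and using $|\ip{Q}{E_s}|\le B^2\cut{E_s}$, we obtain
\begin{equation}\label{girs}
\Big|n^{-3/2}\log\frac{d\PP}{d\QQ}+\frac{t(W)}6\Big|\le\sup_s|\ip{W}{Y_s-1}|+C\sup_s\cut{E_s}+o(1).
\end{equation}
Under $\PP$ the edges of $\eta_1$ are independent. Hence, for any $\eta$ of positive probability with $|\eta|\le Cn^{3/2}$,
\begin{equation}\label{weight}
\lambda^{|\eta|}=\PP(\eta_1=\eta)\exp\Big(\frac{n^{3/2}}2\Big[\ip{W_\eta}{\log(c/W)}+\int W+o(1)\Big]\Big).
\end{equation}
All these errors are uniform in $W$.

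\medskip\noindent
(1) Let $W$ be a discretization of $W_*$ with at most two vertex classes, and work under $\QQ$. Degrees are dominated by Poisson variables of mean $B'\sqrt n$, so $\tau>1$ with probability $1-o(1)$. For $\xi,\xi'\in\{\pm1\}^n$ the process
\[
\ip{\xi\otimes\xi'}{E_s}-\int_0^s\ip{(\xi\otimes\xi')W}{Y_r-1}\,dr
\]
is a martingale with jumps at most $2n^{-3/2}$ and total jump rate $O(n^{3/2})$. By the exponential martingale inequality, it stays in $[-n^{-1/8},n^{-1/8}]$ except with probability $e^{-\Omega(n^{5/4})}$.

Apply Lemma \ref{track} with $K=1$, $\e=n^{-1/8}$ and $\phi=(\xi\otimes\xi')W$, and take a union bound over the $4^n$ choices of signs. With probability $1-o(1)$,
\[
\cut{E_s}\le o(1)+2M\int_0^s\cut{E_r}\,dr\qquad\text{for all }s\le1 .
\]
Gronwall's lemma gives $\sup_s\cut{E_s}=o(1)$, and then $\sup_s|\ip{W}{Y_s-1}|=o(1)$. By \eqref{girs}, this event has $\PP$-probability at least $\exp(-n^{3/2}(t(W_*)/6+o(1)))$.

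On the same event, the bracket in \eqref{weight} for $\eta=\eta_1$ equals $-\int h(W_*)+o(1)$, because $\log W$ is bounded and has at most four blocks. Summing \eqref{weight} proves (1).

\medskip\noindent
(2) We use the weak form of the sparse regularity lemma \cite{Ko,BR}: \emph{for all $B,\e_1>0$ there is $\delta>0$ such that, for large $n$, every $(B,\delta)$-uniform graph $\eta$ has a vertex partition into classes of size at least $\delta n$ for which the block average $W$ of $W_\eta$ satisfies $\cut{W_\eta-W}\le\e_1$.} By uniformity, this $W$ lies in $\cW_B$.

Choose $K\ge1$ with $K\e/8\ge B^3$. Then choose $\e_1$ small in terms of $\e$, $B$ and $M(B,K)$, and finally $\delta$ small in terms of all of these.

A graph $\eta\in\cS$ has fewer than $\delta n$ vertices of degree above $B\sqrt n$, and they meet at most $j_0:=2B\delta n^{3/2}$ edges. Delete these edges and call the result $\eta'$. The possible deleted sets have total weight at most
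\[
\sum_{j\le j_0}\frac{(\lambda n^2)^j}{j!}\le\Big(\frac{e\lambda n^2}{j_0}\Big)^{j_0}\le e^{\e n^{3/2}/4}.
\]
Apply the regularity lemma to $\eta'$. The resulting $W$ satisfies $\cut{W-W_\eta}\le\e_1+4B\delta\le\e$. There are $e^{O(n)}$ possibilities for the partition and $W$. Fix one, and let $\cS'$ be the set of graphs $\eta'$ that produce it. It suffices to show that
\begin{equation}\label{goal}
Z(\cS')\le\exp\big(n^{3/2}(\e/2-F(W))\big).
\end{equation}

Given $\eta_1=\eta'\in\cS'$, the birth times of the edges under $\PP$ are independent, with distribution functions $s+O(n^{-1/2})$. Apply Hoeffding's inequality to each pair of sign vectors and each $s\in\{0,1/n,\dots,1\}$, and use monotonicity between these times. With conditional probability $1-o(1)$ we get $\sup_s\cut{W_{\eta_s}-sW_{\eta'}}\le\e_1$. Thus $\PP(\eta_1\in\cS')\le2\,\PP(\mathcal G)$, where
\[
\mathcal G:=\big\{\eta_1\in S,\ \tau>1,\ \sup\nolimits_s\cut{E_s}\le2\e_1\big\}.
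\]
Apply Lemma \ref{track} under $\PP$, with $\phi=W$ and with $\e/8$ in place of $\e$. On the part of $\mathcal G$ where its conclusion holds, the right side of \eqref{girs} is at most $\e/4$. Therefore
\[
\PP(\mathcal G)\le e^{-B^3n^{3/2}}+\exp\big(n^{3/2}(\e/4-t(W)/6)\big),
\]
and the second term is the larger since $t(W)\le B^3$. For $\eta'\in\cS'$ the bracket in \eqref{weight} is $-\int h(W)+o(1)$, because $W$ is the block average of $W_{\eta'}$. Summing \eqref{weight} over $\cS'$ gives \eqref{goal}. \qed

\end{document}
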